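# Superdiffusion in Locally Perturbed Periodic Lorentz Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The path of a particle reflected by a periodic array of convex scatterers in the plane converges, after rescaling, to Brownian motion. Sinai asked in 1981 whether this survives a change of finitely many scatterers. The answer is known to be positive for finite horizon. In this paper, we prove it for infinite horizon, for every periodic array with two non-parallel corridors and every local perturbation, including those that block corridors. The normalization $\sqrt{n\log n}$ and the covariance are unchanged. We rewrite the perturbed dynamics as the periodic dynamics plus a source at the defect, and estimate this source. The outcome is much stronger than a limit theorem. For every $\varepsilon>0$, the perturbed and the periodic particle can be coupled so that almost surely their first $n$ flight vectors differ by $o(n^\varepsilon)$ in total. This also strengthens the known result for finite horizon.

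## 1 Introduction

In this paper, we determine the long-time behavior of a particle in a locally perturbed periodic Lorentz gas with infinite horizon. The periodic gas is well understood, because it reduces to a billiard on one cell. If the free flights are bounded, the path of $n$ collisions, divided by $\sqrt n$, converges to Brownian motion [2]. If there are open corridors, the normalization is $\sqrt{n\log n}$. This was predicted by Bleher [1] and proved by Szász and Varjú [18], and the functional version is due to Chernov and Dolgopyat [3]. Moving a single scatterer destroys the reduction to a cell, and Sinai asked whether the limit is nevertheless unchanged, see [9, 16].

Our splitting into a periodic part and a source at the defect follows an idea from wave scattering. Lechleiter and Zhang [10], building on Coatléven [6], transplant a locally perturbed problem to the periodic geometry and apply the Floquet-Bloch transform there. They obtain the periodic cell problems, coupled by a term that only involves the solution at the defect. The law of the particle satisfies a similar system. The cell operators are then the twisted transfer operators familiar from [18].

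The coupling term is small for two reasons. First, the defect conserves particles, so the term has no mass at quasimomentum zero. Since the cell dynamics forgets its initial state quickly, each visit to the defect has little effect. Second, there are only $n^{o(1)}$ visits up to time $n$. We carry out the estimate for a class of path functionals that contains the Bloch exponentials. By duality it yields an almost sure approximation of the perturbed path by a periodic one (Theorem 10), and hence the invariance principle (Theorem 12).

Szász and Telcs [17] answered the analogue of Sinai's question for simple random walks. The idea of comparing two paths between rare visits to the defect goes back to them. Dolgopyat, Szász and Varjú [9] settled the Lorentz gas with finite horizon, using their fine recurrence estimates [8]. Recurrence and ergodicity in that case are due to Lenci [11]. For infinite horizon, random walk models were studied in [13, 14]. In the billiard there is the further difficulty that the defect can interrupt a flight that starts arbitrarily far away. Szász [16] describes this case as unsolved, and we know of no later solution.

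The paper proceeds as follows. Section 2 describes the model, and Section 3 treats the periodic gas. In Section 4 we derive the coupled cell problems and count the visits to the defect. Section 5 contains the approximation theorem, and Section 6 the limit theorems and an example. Appendix A proves the hyperbolic estimates for the perturbed array.

*Notation:* We write $\nu(f)=\int f\,d\nu$. A coupling of two laws is a joint law with these marginals. The constants $C,c>0$ may depend on the two arrays and on the disc $B_0$ fixed below.

## 2 Locally Perturbed Periodic Lorentz Gases

A scatterer is a compact convex subset of $\mathbb R^2$ with $C^3$ boundary of positive curvature $K$. Let $\mathcal O$ be a nonempty family of disjoint scatterers that is $\mathbb Z^2$-invariant and finite modulo $\mathbb Z^2$. A *local perturbation* $\mathcal O_{\rm p}$ is a family of disjoint scatterers obtained from $\mathcal O$ by removing and adding finitely many. In both families, $K_{\min}\le K\le K_{\max}$, and distinct scatterers are at least $\tau_{\min}>0$ apart.

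A segment is *free* if it misses the interiors of all scatterers, and a *corridor* is an open strip that meets no scatterer. We assume throughout that one of the following holds.

- The free segments of $\mathcal O$ have bounded length (finite horizon). We then put $a_n=\sqrt n$.
- The array $\mathcal O$ has two non-parallel corridors. We then put $a_n=\sqrt{n\log n}$.

A collision $x=(r,\varphi)$ consists of a boundary point $q(x)$ with arc length $r$ and an outgoing angle $|\varphi|\le\pi/2$. The collision spaces are $M$ and $M_{\rm p}$. The billiard maps $T$ and $T_{\rm p}$ preserve $d\mu=\cos\varphi\,dr\,d\varphi$. The flight vectors are
$$\xi_j(y)=q(T^{j+1}y)-q(T^jy),\qquad \xi^{\rm p}_j(x)=q(T_{\rm p}^{j+1}x)-q(T_{\rm p}^jx).$$
The $\xi_j$ are functions on the cell $M_0=M/\mathbb Z^2$. We denote the projection to the cell by $\pi$, the quotient map by $T_0$, and its normalized invariant measure by $\mu_0$.

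Fix a closed disc $B_0$ about the origin that contains all removed and added scatterers. The *defect set* $D$ consists of those $x\in M_{\rm p}$ for which the convex hull of the two scatterers carrying $x$ and $T_{\rm p}x$ meets $B_0$. Define $D'\subset M$ in the same way with $T$. Then
$$M_{\rm p}\setminus D=M\setminus D',\qquad T_{\rm p}=T\ \text{ on this set.}\tag{1}$$

**Lemma 1.** *There is a finite symmetric set $\mathcal V\subset\mathbb Z^2\setminus\{0\}$ such that, in either array, every free segment of length $\tau$ makes an angle at most $C/\tau$ with some $v\in\mathcal V$. Moreover,*
$$\mu(D)<\infty,\qquad \mu\{x\in D:|\xi_0^{\rm p}|>s\}+\mu_0\{|\xi_0|>s\}\le C/s.$$

*Proof.* A long free segment of $\mathcal O_{\rm p}$ contains a free segment of $\mathcal O$ of comparable length, so we may consider $\mathcal O$. Its scatterers contain all lattice translates of a disc of some radius $\varrho<1$. Let $\mathcal V$ be the set of primitive lattice vectors of length at most $1/\varrho$. Every line of another direction enters one of these discs.

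By compactness, a sufficiently long free segment therefore makes a small angle $\omega$ with some $v\in\mathcal V$. On each turn around the torus it is displaced by $|v|\tan\omega<\varrho$ perpendicularly to $v$. It enters a disc once these displacements add up to a fixed constant. Hence $\omega\tau\le C$.

Finally, $\mu$ is locally the kinematic measure on oriented lines. The flights from $D$ meet a fixed disc, and each line carries boundedly many of them. Together with the bound on the directions, this gives the remaining claims. ∎

We use standard pairs in the sense of Chernov and Dolgopyat, see [4]. Cut the collision spaces into *strips* along the lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$, where $k_0$ is large. A *u-curve* is a curve in one strip with slope $V=d\varphi/dr\in[K_{\min},K_{\max}+1/\tau_{\min}]$, such that $V$ and $\cos\varphi/(K+V)$ obey suitable fixed Lipschitz bounds. Its rays form a diverging beam. We measure its length $|W|=\int(K+V)\,dr$ by the angle through which the rays turn. This is bounded and comparable to the Euclidean length. Time reversal turns u-curves into *s-curves*. A *stable manifold* is an s-curve all of whose forward images are s-curves, and unstable manifolds are defined symmetrically.

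The image of a u-curve is cut into *components* by the discontinuities of the map and the boundaries of the strips. A *standard pair* $\ell$ is a probability measure on a u-curve $W$ whose density has a $1/3$-Hölder logarithm with a fixed large constant. A *standard family* is a mixture $\mathcal G=\int\ell_a\,d\lambda(a)$. We write $|\mathcal G|$ for its mass and put
$$Z(\mathcal G)=\int|W_a|^{-1}\,d\lambda(a).$$

We take two facts from [4, Chapters 4 and 5]. They rest on estimates for single collisions, whose constants depend only on $\tau_{\min}$ and on the bounds for $K$ and its derivative. They therefore hold for both $T$ and $T_{\rm p}$.

**(H1)** The components of the image of a standard pair, with their conditional measures, are standard pairs. A flight of length $\tau$ that ends at angle $\varphi_1$ multiplies lengths by at least
$$1+2K_{\min}\tau/\cos\varphi_1\ \ge\ \Lambda:=1+2K_{\min}\tau_{\min}.$$

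**(H2)** Sliding along stable manifolds from one u-curve to another preserves sets of length zero, and the same holds with time reversed. A $\mu$-null set meets the stable and unstable manifolds of almost every point in sets of length zero.

The next lemma depends on the global geometry of the array. We prove it in Appendix A.

**Lemma 2.** *The following statements hold for $T_{\rm p}$, and in particular for $T$.*

*(a) There are $\vartheta<1$ and $C_0$ with $Z(T_{\rm p}^n\mathcal G)\le\vartheta^nZ(\mathcal G)+C_0|\mathcal G|$ for all $n$ and all standard families.*

*(b) For small $\delta>0$ there is a set $G^s_\delta$ with $|W\setminus G^s_\delta|\le C\delta$ for every u-curve $W$ and with the following property. Let $x\in G^s_\delta$. If an s-curve extends $\delta\Lambda^{-n}$ on both sides of $T_{\rm p}^nx$, then the component of its $n$-th preimage through $x$ extends $\delta$ on both sides. Also, $x$ has a stable manifold extending $\delta$ on both sides.*

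We denote the time reversal of $G^s_\delta$ by $G^u_\delta$. By Lemma 1, the points of a u-curve with flight longer than $s$ have total length at most $C/s$. So for every standard family on $M$,
$$\mathcal G\Big\{\max_{j<k}|\xi_j|>s\Big\}\le Ck\,\big(Z(\mathcal G)+|\mathcal G|\big)/s.\tag{2}$$

An *elementary law* is a finite convex combination of normalized Lebesgue measures on closed parallelograms, each lying inside a strip and having two sides of unstable slope. Such a law is a standard family with $Z<\infty$ and is bounded by a multiple of $\mu$. Elementary laws are dense in total variation among the absolutely continuous laws.

## 3 The Periodic Lorentz Gas

We first recall two known results. Let $X_n\in C([0,1];\mathbb R^2)$ be the polygon with vertices $X_n(j/n)=(\xi_0+\dots+\xi_{j-1})/a_n$.

**Theorem 3.** *The map $T$ is conservative. Under $\mu_0$, the polygons $X_n$ converge in law to a Brownian motion with nondegenerate covariance matrix $\Sigma$.*

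See [2, 7, 15] for finite horizon and [3, 18] for infinite horizon.

**Theorem 4.** *There is $\theta<1$ with the following property. Every standard pair on a curve $W\subset M$ has a coupling $(y,y')$ with $\mu_0$ such that, for each $k$, the points $T_0^k\pi y$ and $T_0^ky'$ lie on a common stable manifold with probability at least $1-C\theta^k/|W|$.*

This is the coupling lemma of [4, Section 7.5]; see also [5], which includes infinite horizon. It is usually stated for families with bounded $Z$. The form above follows by first iterating $C(1+|\log|W||)$ times and then enlarging $\theta$.

For a function $\Psi$ of a sequence of vectors, we write $\ell(\Psi)$ for the mean of $\Psi(\xi_0,\xi_1,\dots)$.

**Lemma 5.** *Suppose that $|\Psi(\zeta)-\Psi(\zeta')|\le\min\{1,w\sum_j|\zeta_j-\zeta'_j|\}$. Then for every standard pair $\ell$ on $W\subset M$ and all $k,s\ge1$,*
$$|\ell(\Psi)-\mu_0(\Psi)|\le C\Big(\frac{\theta^k}{|W|}+wks+\frac ks\Big)+\ell\Big\{\max_{j<k}|\xi_j|>s\Big\}.$$

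*Proof.* Use the coupling of Theorem 4. Suppose that the two points share a stable manifold at time $k$ and that none of their first $k$ flights exceeds $s$. Stable manifolds contract exponentially, so $\sum_j|\xi_j(y)-\xi_j(y')|\le2ks+C$. Theorem 4 and Lemma 1 bound the probability of the complementary event. ∎

Take $w=C/a_n$, $s=a_n^{1/2}$ and $k=\lceil a_n^{1/4}\rceil$, and use (2). We see that the convergence in Theorem 3 also holds for standard pairs. In the bounded Lipschitz metric it is uniform over all pairs whose length is bounded below. Applying this on successive scales gives an escape estimate.

**Lemma 6.** *Let $0<\beta<1$ and $\delta>0$. There are a scatterer $B_*\in\mathcal O\cap\mathcal O_{\rm p}$ and an integer $n_0$ with the following property. For every standard pair on $B_*$ of length at least $\delta$ and every $n\ge1$, with probability at least $(2n)^{-\beta}$ the $T$-orbit avoids $D'$ at the times $0\le j<n$ and avoids $B_*$ at the times $n_0\le j\le n$.*

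*Proof.* Put $\eta=1-2^{-\beta}<1/2$ and $Z_1=\max\{1/\delta,4C_0\}$. Let $b$ be the limiting Brownian motion. It has a bounded density at time one and does not hit given points. So we can choose $\kappa>0$ and then $\kappa'>0$ such that, for every $|z|\ge\kappa$, with probability at least $1-\eta/4$,
$$|z+b(1)|\ge6\kappa\qquad\text{and}\qquad\min_{t\le1}|z+b(t)|\ge3\kappa'.$$

Let $m\ge m_0$ be large. Let $\mathcal G$ be a family of mass one with $Z(\mathcal G)\le Z_1$, lying at distance at least $\kappa a_m$ from the origin. Its curves shorter than $\eta/(2Z_1)$ carry mass at most $\eta/2$. On each other curve the uniform convergence applies. With probability at least $1-\eta/2$, the first $m$ flights stay outside the disc of radius $2\kappa'a_m$ and end outside the disc of radius $5\kappa a_m$.

Keep those components of $T^m\mathcal G$ that contain the end of such an orbit. They have mass at least $1-\eta$. Orbits ending in the same component hit the same scatterers. Hence all kept orbits stay outside the disc of radius $\kappa'a_m$, so they avoid $D'$, and they end at distance at least $\kappa a_{2m}$. After normalization, the kept family satisfies
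$$Z\le2(\vartheta^mZ_1+C_0)\le Z_1.$$
We can therefore repeat the argument with $2m$ in place of $m$.

Choose $B_*$ at distance at least $\kappa a_{m_0}$, and run stages of lengths $m_0,2m_0,4m_0,\dots$. At most $\log_2(2n)$ stages cover $n$ collisions, and each retains a fraction at least $2^{-\beta}$. After a fixed number of stages the avoided discs contain $B_*$. ∎

## 4 Periodized Problems for the Perturbed Gas

We now transfer the perturbed dynamics to the cell. For a finite measure $\nu$ on $M_{\rm p}$ and $\alpha\in\mathbb R^2$, define
$$\mathcal J\nu(\alpha)=\pi_*\big(e^{i\alpha\cdot q}\,\nu|_{M\cap M_{\rm p}}\big)+\Big(\int_{M_{\rm p}\setminus M}e^{i\alpha\cdot q}\,d\nu\Big)\mu_0 .$$
The first term is the Floquet-Bloch transform. The second moves the mass on the added scatterers into the periodic geometry, and plays the role of the change of variables in [10]. The cell operators are $L_\alpha\lambda=(T_0)_*(e^{i\alpha\cdot\xi_0}\lambda)$.

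Let $x_0$ have an absolutely continuous law, and let $\nu_j$ be the law of $x_j=T_{\rm p}^jx_0$. We also periodize whole paths. The *$j$-th periodized sequence* begins with $\xi^{\rm p}_0,\dots,\xi^{\rm p}_{j-1}$. If $x_j\in M$, it continues with the flights of the $T$-orbit of $x_j$. Otherwise it continues with those of an independent point of law $\mu_0$.

Given a bounded function $\Phi$ of the first $n$ entries of a sequence, let $u_j$ be its value on the $j$-th periodized sequence, averaged over the independent point. Thus $u_j$ is a function of $x_0$, and $u_n=\Phi(\xi^{\rm p})$.

**Theorem 7.** *The transforms $\hat\nu_j=\mathcal J\nu_j$ solve the coupled family*
$$\hat\nu_{j+1}(\alpha)=L_\alpha\hat\nu_j(\alpha)+f_j(\alpha),\qquad f_j(\alpha)=\mathcal J\big((T_{\rm p})_*(1_D\nu_j)\big)(\alpha)-L_\alpha\mathcal J(1_D\nu_j)(\alpha),\tag{3}$$
*and $f_j(0)$ has total mass zero. Moreover, for $l\le n$,*
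$$u_l-u_0=\sum_{j<l}1_D(x_j)\,(u_{j+1}-u_j).\tag{4}$$

*Proof.* By (1), $\mathcal J(T_{\rm p})_*$ and $L_\alpha\mathcal J$ agree on measures carried by $M_{\rm p}\setminus D$. Both preserve the total mass at $\alpha=0$. This proves the first part. If $x_j\notin D$, then (1) shows that the $j$-th and $(j+1)$-st periodized sequences coincide, which gives (4). ∎

For $\Phi(\zeta)=\exp(i\alpha\cdot\sum_{j<n}\zeta_j)$, the mean of $e^{i\alpha\cdot q(x_0)}u_j$ is the total mass of $L_\alpha^{n-j}\hat\nu_j(\alpha)$. So (4) is Duhamel's formula for (3), extended to general functionals.

To use it, we must know how often the source acts. We first exclude trapping at the defect, following Sinai's version of Hopf's argument; compare [4, Chapter 6] and [11].

**Theorem 8.** *The map $T_{\rm p}$ is conservative and ergodic.*

*Proof.* Let $x\in D$ and $y=T_{\rm p}x$. If $y\notin M$, then $y\in D$. Otherwise $y\in TD'$, by (1) and injectivity. By Theorem 3, the $T$-orbit of almost every such $y$ enters $D'$. Up to the first entrance it is a $T_{\rm p}$-orbit, and the entrance point lies in $D$. Hence almost every point of $D$ returns to $D$. The sets $D$ have finite measure and exhaust $M_{\rm p}$ as $B_0$ grows, so $T_{\rm p}$ is conservative.

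Let $g>0$ be integrable and constant on each scatterer, and let $f$ be Lipschitz with compact support. By Hopf's ratio theorem, the quotients
$$\sum_{j<n}f\circ T_{\rm p}^{\pm j}\Big/\sum_{j<n}g\circ T_{\rm p}^{\pm j}$$
have limits $f^\pm$ that agree almost everywhere. It suffices to show that these limits are constant. Fix a level. Let $\chi^\pm$ be the indicator of the set where the denominators diverge and $f^\pm$ exists and exceeds this level. Then $\chi^+$ is constant on stable manifolds, and $\chi^-$ on unstable ones.

Let $x$ be an interior point such that every positive power of $T_{\rm p}$ is smooth near $x$. We claim that $\chi^+$ is almost everywhere constant near $x$. Choose a large number $A$, then a large integer $N$, and then a small neighborhood $U$ of $x$. The map $T_{\rm p}^{-N}$ preserves $\mu$ and expands stable vectors by at least $\Lambda^N$. It therefore maps the stable cones over $T_{\rm p}^NU$ to within an angle $1/A$ of a single stable direction $e$.

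Let $W$ be a straight segment close to $x$, of unstable slope and small length $h$. Its image under $T_{\rm p}^N$ has length at least $\Lambda^Nh$ and consists of at most $N+2$ u-curves. Apply Lemma 2(b) to them with $\delta=Ah$, and pull back. Outside a subset of relative length $CNA\Lambda^{-N}<1/10$, every point of $W$ lies on the preimage $\gamma$ of a stable manifold that extends $Ah$ on both sides. Over this length, all the curves $\gamma$ stay within distance $Ch$ of one line of direction $e$.

Now consider the segments of direction $e$ and length $cAh$ centered at points of $W$. Apply the time reversal of Lemma 2(b) to each of them. Outside a subset of length $Ch$, its points have unstable manifolds long enough to cross all the curves $\gamma$. These constants do not depend on $A$. So for large $A$, the crossing manifolds cover a set of positive measure. By (H2), on one of them $\chi^+=\chi^-$ almost everywhere, so $\chi^+$ is almost everywhere constant there. Sliding along the curves $\gamma$ shows that $\chi^+$ is constant on at least nine tenths of $W$.

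The same holds for every subsegment. Hence $\chi^+$ is almost everywhere constant on $W$, since otherwise the Lebesgue density theorem and continuity would give a subsegment with mean $1/2$. Using two different slopes and Fubini's theorem, we obtain the claim. By time reversal it also holds at points near which every negative power of $T_{\rm p}$ is smooth.

Points with a tangential or infinite flight in their future lie on countably many strictly decreasing curves. Those with such a flight in their past lie on countably many strictly increasing curves. Only countably many points are of both kinds, and removing them does not disconnect an open cylinder. So $\chi^+$ is almost everywhere constant over each scatterer.

Finally, join the interiors of two scatterers by a generic segment. Consecutive scatterers along it are linked by an open set of flights, so all these constants agree. ∎

**Theorem 9.** *Let $N_n=\#\{j<n:x_j\in D\}$. For almost every $x_0\in M_{\rm p}$ and every $\beta>0$, we have $N_n=O(n^\beta)$.*

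*Proof.* We may assume that $x_0$ has an elementary law $\mathcal G$ and that $\beta<1$. By Lemma 2(b), there is $\delta>0$ such that $G^u_\delta$ has positive measure over every scatterer. Take $B_*$ and $n_0$ from Lemma 6.

Call a time $j$ *good* if the component of $T_{\rm p}^j\mathcal G$ through $x_j$ lies on $B_*$ and has length at least $\delta$. Given the components up to a good time $j$, the point $x_j$ is distributed according to a standard pair. By Lemma 6 and (1), with conditional probability at least $(2n)^{-\beta}$ there is no good time in $[j+n_0,j+n]$. Applying this at every $n_0$-th good time gives
$$\mathbb P\{\text{more than }kn_0\text{ good times in }[0,n]\}\le\big(1-(2n)^{-\beta}\big)^k.$$
Take $k=\lceil n^{2\beta}\rceil$. By the Borel-Cantelli lemma, there are almost surely $O(n^{2\beta})$ good times up to $n$.

Let $Y$ be the part of $G^u_\delta$ over $B_*$. Almost surely $x_0$ is an interior point of its curve, so this curve extends $\delta\Lambda^{-j}$ on both sides for all large $j$. By Lemma 2(b), every large $j$ with $x_j\in Y$ is good. By Theorem 8 and Hopf's ratio theorem, the ratio of $N_n$ to the number of visits to $Y$ tends to $\mu(D)/\mu(Y)<\infty$. Thus $N_n=O(n^{2\beta})$, and $\beta$ was arbitrary. ∎

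## 5 The Approximation Theorem and Error Estimates

We now estimate the sum in (4) and obtain the main result.

**Theorem 10.** *Assume that $\mathcal O$ has finite horizon or two non-parallel corridors, and let $\mathcal O_{\rm p}$ be any local perturbation. Let $\nu_{\rm p}$ and $\nu$ be absolutely continuous laws on $M_{\rm p}$ and $M$, and let $\varepsilon>0$. Then there is a coupling $(x,y)$ of $\nu_{\rm p}$ and $\nu$ such that almost surely*
$$\sum_{j<n}\big|\xi^{\rm p}_j(x)-\xi_j(y)\big|=o(n^\varepsilon).\tag{5}$$

**Remark 11.** (a) The perturbation need not be small, and added scatterers may lie inside corridors.

(b) The assumption on $\mathcal O$ enters only through Theorem 3. We do not treat arrays whose corridors are all parallel, where the two coordinates need different normalizations.

*Proof of Theorem 10.* We may assume $\varepsilon<1$. Call a pair $(x,y)$ *close* if
$$\sum_j(1+j)^{-\varepsilon}|\xi^{\rm p}_j(x)-\xi_j(y)|<\infty.$$
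By Kronecker's lemma, close pairs satisfy (5).

*Step 1: Truncation.* First let $x_0$ have an elementary law $\mathcal G$, which we compare with $\mu_0$. Constants may now depend on $\mathcal G$ and $\varepsilon$. Enlarge $B_0$ so that $\mathcal G\le C\mu|_D$. The first return map preserves $\mu|_D$. Hence, for every $i$,
$$\text{the law of the point of the }i\text{-th visit to }D\text{ is at most }C\mu|_D.\tag{6}$$

For a large integer $m$ put $w_j=(m+j)^{-\varepsilon}$, and equip $(\mathbb R^2)^n$ with the metric
$$d(\zeta,\zeta')=\min\Big\{1,\sum_{j<n}w_j|\zeta_j-\zeta'_j|\Big\}.$$
We shall prove that
$$|\mathbb E\,\Phi(\xi^{\rm p})-\mu_0(\Phi)|\le\rho(m),\qquad\rho(m)\to0\ \text{ as }m\to\infty,\tag{7}$$
uniformly in $n$ and in all $\Phi$ that are $1$-Lipschitz for $d$.

Put $\beta=\varepsilon/12$, and let $\sigma$ be the first $j$ with $N_j>(m+j)^\beta$. By Theorem 9, $\mathbb P\{\sigma<\infty\}\to0$ as $m\to\infty$. Let $E_j=\{\sigma>j,\ x_j\in D\}$. Identity (4) with $l=\min\{\sigma,n\}$ gives
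$$|\mathbb Eu_n-\mathbb Eu_0|\le\mathbb P\{\sigma<\infty\}+\sum_{j<n}\big|\mathbb E[1_{E_j}(u_{j+1}-u_j)]\big|.\tag{8}$$

*Step 2: Long flights after a visit.* Split the times into blocks $J\le m+j<2J$, where $J=m,2m,4m,\dots$. In a given block put $s=J^{\varepsilon/2}$, and choose $k\le C\log J$ with $\theta^k\le J^{-2}$. Let $F_J$ be the set of $x\in D$ for which one of the following flights is longer than $s$:

- the perturbed flight from $x$;
- one of the first $k+1$ periodic flights from $x$, if $x\in M$;
- one of the first $k$ periodic flights from $T_{\rm p}x$, if $T_{\rm p}x\in M$.

By Lemma 1, the points of $D$ with perturbed flight longer than $R=s^{1/3}$ have measure at most $C/R$. For the other points, $x$ and $T_{\rm p}x$ lie in a fixed set of $CR^2$ cells. Lemma 1 and the invariance of $\mu_0$ therefore give
$$\mu(F_J)\le C/R+CR^2k/s\le CkJ^{-\varepsilon/6}.\tag{9}$$

*Step 3: One source term.* We compare both $u_j$ and $u_{j+1}$ with the same quantity,
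$$v_j=\int\Phi\big(\xi^{\rm p}_0,\dots,\xi^{\rm p}_{j-1},0,\xi_0(y),\xi_1(y),\dots\big)\,d\mu_0(y).$$
The cancellation of $v_j$ in the difference corresponds to the vanishing mass of $f_j(0)$. We claim that for $u=u_j$ and for $u=u_{j+1}$,
$$\big|\mathbb E[1_{E_j}(u-v_j)]\big|\le CJ^{-2}+CkJ^{-\varepsilon/2}\,\mathbb P(E_j)+C\,\mathbb P\big(E_j\cap\{x_j\in F_J\}\big).\tag{10}$$

First replace the entry of index $j$ in the periodized sequence by $0$. This costs at most $w_js\le J^{-\varepsilon/2}$ unless the entry is longer than $s$. In that case either $x_j\in F_J$, or the entry comes from the independent point, for which the probability is at most $C/s$. If the sequence uses the independent point, it now has mean $v_j$, by the invariance of $\mu_0$.

Otherwise the entries after index $j$ are the periodic flights from a point $y$. Here $y=Tx_j$ for $u=u_j$, and $y=x_{j+1}$ for $u=u_{j+1}$. The event $\{\sigma>j\}$ depends only on the scatterers hit up to time $j$. By (1), the event $\{x_j\in D\}$ depends only on the scatterers carrying $x_j$ and $y$. So on the remaining part of $E_j$, the law of $y$ consists of whole components of $T\big((T_{\rm p}^j\mathcal G)|_M\big)$ or of $T_{\rm p}^{j+1}\mathcal G$, respectively. By Lemma 2(a), it is a standard family with $Z\le C$ and mass at most $\mathbb P(E_j)$.

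On each of its curves, the earlier flight $\xi^{\rm p}_i$ varies by at most $C\Lambda^{i-j}$. Freezing these flights at one point of the curve changes $\Phi$ and $v_j$ by at most
$$C\sum_{i<j}w_i\Lambda^{i-j}\le Cw_j.$$
What remains is a function of the periodic flights from $y$, to which Lemma 5 applies with $w=J^{-\varepsilon}$. Integrating that lemma over the family proves (10).

*Step 4: Summation.* Within one block, the events $E_j$ concern only the first $(2J)^\beta+1$ visits to $D$. Together with (6), this gives
$$\sum_j\mathbb P(E_j)\le CJ^\beta,\qquad\sum_j\mathbb P\big(E_j\cap\{x_j\in F_J\}\big)\le CJ^\beta\mu(F_J),$$
where the sums run over the block. By (9) and (10), the block contributes at most $CJ^{-\varepsilon/12}\log J$ to (8). The sum over all blocks is at most $Cm^{-\varepsilon/12}\log m$. Lemma 5 and (2) also give $|\mathbb Eu_0-\mu_0(\Phi)|\le Cm^{-\varepsilon/2}\log m$. This proves (7).

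*Step 5: Construction of the coupling.* By Kantorovich-Rubinstein duality, (7) yields a coupling of the first $n$ flights with $\mathbb E\,d\le\rho(m)$. Extend it to a coupling of the full flight sequences. The marginals do not depend on $n$, so a subsequence of these couplings converges weakly in the product topology. For fixed $l$, the event $\sum_{j<l}w_j|\zeta_j-\zeta_j'|\le1$ is closed, and hence has probability at least $1-\rho(m)$ in the limit. Let $l\to\infty$, and lift to the initial points by disintegration. Thus $\mathcal G$ and $\mu_0$ have couplings under which the pair is close with probability arbitrarily near one.

This property passes to limits in total variation, so it holds for $\nu_{\rm p}$ and $\mu_0$. Taking $\mathcal O_{\rm p}=\mathcal O$ shows that it holds for $\nu$ and $\mu_0$. Closeness is transitive, so gluing the two couplings along $\mu_0$ gives the property for $\nu_{\rm p}$ and $\nu$.

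Now choose a coupling under which close pairs have probability at least $1/2$, and keep its restriction to these pairs. The unused parts of the marginals are absolutely continuous and have equal mass. Repeat the construction with them. The sum of all kept measures is a coupling of $\nu_{\rm p}$ and $\nu$ that is carried by close pairs. ∎

## 6 Limit Theorems and an Example

The answer to Sinai's question follows at once. Let $\bar\tau=\mu_0(|\xi_0|)<\infty$ be the mean free path of the periodic gas, and let $Q(t)$ be the position of the perturbed particle at time $t$, moving with unit speed.

**Theorem 12.** *Let $\mathcal O$ have two non-parallel corridors, let $\mathcal O_{\rm p}$ be any local perturbation, and let the initial law be absolutely continuous. Then the polygons with vertices*
$$\frac{q(x_j)}{\sqrt{n\log n}}\quad\text{at the times } j/n,\quad 0\le j\le n,$$
*converge in law to Brownian motion with the covariance $\Sigma$ of the periodic gas. As $\lambda\to\infty$, the processes $t\mapsto Q(\lambda t)/\sqrt{\lambda\log\lambda}$ converge in law to Brownian motion with covariance $\Sigma/\bar\tau$.*

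*Proof.* Under the coupling of Theorem 10,
$$\max_{j\le n}|q(T_{\rm p}^jx)-q(T^jy)|=o(n^\varepsilon)$$
almost surely. So the first claim follows from Theorem 3. By (5) and Birkhoff's theorem for the ergodic map $T_0$, the time of the $n$-th perturbed collision is $n\bar\tau+o(n)$ almost surely. The second claim follows by a random change of time. ∎

Theorem 10 transfers almost sure results in the same way. For finite horizon, Melbourne and Nicol [12] proved that the periodic path can be approximated almost surely by Brownian motion with an error $O(n^{1/2-c})$. This now holds for every local perturbation, which strengthens the weak convergence proved in [9].

As an example, place discs of radius $\varrho<1/2$ at the points of $\mathbb Z^2$. Add one disc centered at $(1/2,1/2)$, with radius strictly between $1/2-\varrho$ and $1/\sqrt2-\varrho$. It closes a horizontal and a vertical corridor completely. A flight leaving this disc exceeds $s$ with probability of order $1/s$, so it does not even have a finite mean length. Nevertheless, the perturbed gas is recurrent and ergodic, and it has the same superdiffusive limit as the periodic gas.

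## Appendix A: Hyperbolic Estimates

We prove Lemma 2. The scheme is that of [4, Chapter 5], and the additional work concerns long flights in the perturbed array.

Call a scatterer $B$ *regular* if $B$ and all $B+v$, $v\in\mathcal V$, belong to both arrays. All but finitely many scatterers are regular. We use two observations.

- By Lemma 1, the flights from a given scatterer come within distance one of at most $C$ scatterers whose distance from it lies in $[t,t+1]$.
- A line nearly parallel to $v$ that meets or passes close to two of $B-v$, $B$, $B+v$ does so in this order. Indeed, these sets are strictly separated by lines transversal to $v$.

*Proof of Lemma 2(a).* Let $W$ be a u-curve with $|W|\le\delta_0$. Let $\lambda_i$ be the reciprocal of the least expansion on the $i$-th component of its image. We show that $\sum_i\lambda_i$ is bounded by a constant less than one if $\delta_0$ is small.

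The rays that first hit a given scatterer $B$ form at most $C$ intervals. Indeed, between the rays of two such intervals lies a whole scatterer. Since the rays diverge, the corresponding points of $B$ are at least $c$ apart. Each interval gives at most one component per strip. By (H1), a component in the $k$-th strip has $\lambda_i\le C\tau^{-1}k^{-2}$.

Let $B$ be regular and at distance $\tau\ge\tau_0$, with $\tau_0$ large. A flight to $B$ makes an angle at most $C/\tau$ with some $v\in\mathcal V$, and its line misses the interior of $B-v$. So this line is within $C/\tau$ of a parallel line that misses the interior of $B$. It follows that $\cos\varphi_1\le C\tau^{-1/2}$. Only strips with $k\ge c\tau^{1/4}$ occur, and $B$ contributes at most $C\tau^{-5/4}$. Each of the finitely many irregular scatterers at distance at least $\tau_0$ contributes at most $C/\tau_0$. All distant scatterers together therefore contribute at most $C\tau_0^{-1/4}$.

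There are at most $C(\tau_0)$ nearer scatterers. Fix a large $k_1$, and let $\delta_0$ be small. If one ray hits a near scatterer with $\cos\varphi_1\ge k_1^{-2}$, then the lines of all rays of $W$ meet this scatterer. The order of two disjoint scatterers along these lines cannot change, so at most one near scatterer is hit in this way. The beam is too narrow to contain a whole scatterer, so the rays hitting this one form a single interval. Altogether,
$$\sum_i\lambda_i\le\Lambda^{-1}+C/k_0+C\tau_0^{-1/4}+C(\tau_0)/k_1.$$
This is less than one if we choose $k_0,\tau_0,k_1,\delta_0$ in this order.

For small $\delta_0$, the density of a standard pair $\ell$ on $W$ is nearly constant. The $i$-th component $W_i$ then has mass at most $(1+o(1))\lambda_i|W_i|/|W|$. Hence $Z(T_{\rm p}\ell)\le\vartheta/|W|$ with $\vartheta<1$.

In a general family, cut the longer curves into pieces of length between $\delta_0/2$ and $\delta_0$. This adds at most $2|\mathcal G|/\delta_0$ to $Z$, and rejoining the images of the pieces can only decrease $Z$. So $Z(T_{\rm p}\mathcal G)\le\vartheta Z(\mathcal G)+C|\mathcal G|$, and (a) follows by iteration. ∎

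*Proof of Lemma 2(b).* Let $C_1$ be large. Call a point $y$ with flight length $\tau$ *$\delta$-clear* if the following two conditions hold.

1. The distance from $y$ to the boundary of its strip exceeds $C_1\delta$.
2. For $0\le t\le\tau$, the point of the flight at distance $t$ from its start is farther than $h(t)=C_1\delta(\tau-t+1)/\tau$ from every scatterer other than the two at its ends.

Let $G^s_\delta$ be the set of $x$ such that $T_{\rm p}^nx$ is $\delta\Lambda^{-n}$-clear for all $n\ge0$.

Suppose that $y$ is $\delta$-clear and that an s-curve extends $\delta/\Lambda$ on both sides of $T_{\rm p}y$. Move along this curve, and follow the preimage by continuity until it has traveled a distance $\delta$. By (H1) with time reversed, the image travels at most $\min\{\delta/\Lambda,C\delta/\tau\}$. So the start of the flight moves by at most $C\delta$, and its end by at most $C\delta/\tau$. By the two conditions, the preimage stays in its strip and the flight touches no third scatterer. The continuation is therefore never interrupted.

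Induction gives the claim on preimages. Pulling back straight segments from time $n$ and applying the Arzelà-Ascoli theorem gives the stable manifold.

We next show that the points of a u-curve that are not $\delta$-clear have total length at most $C\delta$. For the first condition this is immediate. Suppose that the second fails at distance $t$ and at a scatterer $B$. The distance to $B$ is convex along the line of the flight, and it is at least $\tau_{\min}$ at both ends of the flight. So the whole line misses the interior of $B$, while passing within $h(t)\le C\delta$ of it.

The rays diverge, so those that miss $B$ by at most $h$ form a set of length at most $Ch/t$. The irregular scatterers and those within a fixed large distance therefore contribute $C\delta$ in total.

For any other $B$, the flight makes an angle $\omega\le C/t$ with some $v\in\mathcal V$. The rays with $\omega\le C_2\delta$ have total length at most $C\delta$. If $\omega>C_2\delta$ and $C_2$ is large, translation by $\pm v$ displaces the line by more than $h(t)$ and by less than the width of $B$. So the line enters $B-v$ or $B+v$. The first is impossible, because the flight would have ended before passing $B$. Hence $\tau-t\le C$ and $h(t)\le C\delta/t$. The contribution of $B$ is then at most $C\delta/t^2$, and these contributions sum to $C\delta$.

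Finally, let $\ell$ be the uniform law on a u-curve $W$. The bound just proved and part (a) give
$$|W\setminus G^s_\delta|\le|W|\sum_{n\ge0}C\delta\Lambda^{-n}Z(T_{\rm p}^n\ell)\le C\delta.\qquad∎$$
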